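\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ca}{\mathcal A}
\newcommand{\cb}{\mathcal B}
\newcommand{\cc}{\mathcal C}
\newcommand{\e}{\mathcal E}

\newtheorem{defn}{Definition}[section]
\newtheorem{thm}[defn]{Theorem}
\newtheorem{lem}[defn]{Lemma}

\title{Diophantine Approximation with Products of Two Primes:
the Exponent $0.495$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section{Introduction}

Write $\|\xi\|$ for the distance between $\xi$ and $\Z$, and let $\alpha$
be irrational. By Dirichlet's theorem the inequality
\begin{equation}\label{ineq}
\|n\alpha\|\leq n^{-\tau}
\end{equation}
has infinitely many solutions when $\tau=1$. Much less is known if the
factorisation of $n$ is prescribed. For prime $n$, Vinogradov,
\cite{vinogradov}, obtained the range $\tau<\frac15$. The endpoint was
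moved to $\frac14$ by Vaughan, \cite{vaughan}, to $\frac3{10}$ and then
$\frac7{22}$ by Harman, \cite{har83,har96}, to $\frac{16}{49}$ by
Heath-Brown and Jia, \cite{hbj}, and to $\frac13$ by Matom\"aki,
\cite{mat}. Unpublished work of Maynard giving some $\tau>\frac13$ is
reported in \cite{ls}.

For $n$ with at most two prime factors Harman, \cite{har83}, reached
$\tau<0.46$. Irving, \cite{irving}, studied the set $\e_2$ of numbers with
exactly two prime factors. By means of a Type II estimate, resting on
bounds for Kloosterman sums, he showed that (\ref{ineq}) has infinitely
many solutions in $\e_2$ if $\tau<\frac8{23}=0.347\ldots$. This is still
the exponent quoted by Nath and Rahaman, \cite{nr}. They adapt the method
to smooth numbers, with $\tau<\frac6{17}$, and remark that $\frac25$ is
the most it could give.

We shall extend Irving's main theorem to all $\tau\leq0.495$. We keep his
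setting. Thus $\tau\in(0,1)$ is fixed, $(a,q)=1$, the parameters $x,z$
satisfy
$$\tfrac12q^{\frac{1-\tau}{1+\tau}}\leq z\leq2q^{\frac{1-\tau}{1+\tau}},
\qquad\tfrac12q^{\frac2{1+\tau}}\leq x\leq2q^{\frac2{1+\tau}},$$
and
$$\ca=\{n\in(\tfrac x4,x]:n\equiv ak\pmod q\text{ for some }
k\in[0,z)\cap\Z\}.$$
In particular $qz\asymp x$ and $z^2\asymp x^{1-\tau}$. Put
$$\tau_0=1-\frac1{1.9802}=\frac{4901}{9901}>0.495.$$

\begin{thm}\label{mainthm}
Fix $\tau\in(0,\tau_0)$. For all large $q$, uniformly in $a$, $x$ and $z$,
$$\#(\ca\cap\e_2)\gg\frac{z^2}{\log z}.$$
\end{thm}

The argument has the following consequences for Diophantine approximation.

\begin{thm}\label{diophantine}
Let $\alpha$ be irrational and let $0<\tau<\tau_0$.
\begin{enumerate}
\item There is a $\kappa=\kappa(\tau)>0$ such that (\ref{ineq}) has
infinitely many solutions $n=p_1p_2$ in which $p_1,p_2$ are distinct
primes, both at least $n^\kappa$.
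\item For every real $\beta$, infinitely many $n$ with at most two prime
factors satisfy $\|n\alpha+\beta\|\leq n^{-\tau}$.
\end{enumerate}
\end{thm}

The proof has two steps. The first is a simple remark which seems to have
gone unused in this problem: if $\|p\alpha\|$ is small then so is
$\|2p\alpha\|$. It is therefore enough to find numbers with \emph{at most}
two prime factors, and no Type II estimate is needed. The set $\ca$ has
level of distribution $D=z^{2-\epsilon}$. The strongest weighted linear
sieve of which we are aware is that of Greaves, \cite{gr86}; see also
\cite[Chapter 5]{grbook}. It finds numbers with at most two prime factors
in sequences bounded by $D^g$ when $g<2-0.04456\ldots$. Together with the
remark this already gives $\tau<0.4886$, which we regard as the real
benchmark. The second step, which occupies most of the paper, passes it by
improving Greaves's constant.

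\begin{thm}\label{sieve}
Let $\rho$ be a fixed multiplicative function such that
\begin{equation}\label{density}
0\leq\rho(p)<p,\qquad\sum_{p\leq y}\frac{\rho(p)\log p}p=\log y+O(1).
\end{equation}
Let $\cb$ be a finite sequence of positive integers, none exceeding
$D^{1.9802}$, and suppose that for some $X>0$
\begin{equation}\label{level}
\sum_{d\leq D}\mu^2(d)\left|\#\{n\in\cb:d\mid n\}-\frac{\rho(d)}dX\right|
\leq\frac X{(\log D)^2}.
\end{equation}
If $D$ is large in terms of $\rho$, then at least
$$0.002\,X\prod_{p<D}\left(1-\frac{\rho(p)}p\right)$$
members of $\cb$ have at most two distinct prime factors and no prime
factor below $D^{0.0044}$.
\end{thm}

We use logarithmic weights, which were developed by Richert,
\cite{richert}. The idea of carrying such weights through a
Buchstab--Rosser iteration is due to Greaves, \cite{gr82}; see also
Halberstam and Richert, \cite{hr}. In that iteration a term is discarded
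when its level is less than the square of its sifting limit. We retain it
until the level is less than the $\frac97$th power. To make this possible
we truncate the weights afresh at every second step, in such a way that
the larger primes receive weight one half, as in Kuhn's sieve.

The natural goal for this approach is $\tau<\frac12$, which corresponds to
the limit $g=2$ imposed by the parity problem. We do not attain it. Nor do
we extend the range of Irving's asymptotic formula for products $p_1p_2$
with factors of prescribed sizes, since the numbers counted in Theorem
\ref{mainthm} are allowed to be of the form $2p$.

\section{Notation and Useful Results}

The letter $p$ always stands for a prime, and $\epsilon$ for an
arbitrarily small positive number. Implied constants may depend on $\tau$,
$\rho$ and $\epsilon$. For a finite sequence $\cc$ we let $\cc_d$ be the
subsequence of multiples of $d$. Put
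$$\Pi(w)=\prod_{p<w}\left(1-\frac{\rho(p)}p\right).$$
Partial summation in (\ref{density}) gives a constant $c_\rho>0$ for which
\begin{equation}\label{mertens}
\Pi(w)=\frac{c_\rho}{\log w}\left(1+O\left(\frac1{\log w}\right)\right).
\end{equation}

Let $F,f$ be the continuous functions of the linear sieve. They are
determined by $sF(s)=2e^\gamma$ for $0<s\leq3$, by $f(s)=0$ for $s\leq2$,
and by
$$(sF(s))'=f(s-1)\quad(s>3),\qquad(sf(s))'=F(s-1)\quad(s>2).$$
The only sieve result we assume is the following, for which see
\cite[(12.12), (12.13)]{opera}.

\begin{lem}\label{linear}
Let $Y\geq0$, $y\geq w\geq2$ and $s=\log y/\log w$. The number of members
of $\cc$ with no prime factor below $w$ lies between
$$Y\Pi(w)(f(s)-o(1))-R\quad\text{and}\quad Y\Pi(w)(F(s)+o(1))+R.$$
Here $R$ is the sum of $|\#\cc_m-\rho(m)Y/m|$ over the squarefree
$m\leq y$ composed of primes below $w$, and $o(1)$ tends to $0$ as
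$y\to\infty$, uniformly in $\cc,Y$ and $w$.
\end{lem}

For $v>0$ we write
$$\Phi^+(u,v)=\frac{F(u/v)}{2e^\gamma v}\quad(u>0),\qquad
\Phi^-(u,v)=\frac{f(u/v)}{2e^\gamma v}\quad(u\in\mathbb R).$$
Then $\Phi^+(u,v)=1/u$ for $u\leq3v$, and $\Phi^-(u,v)=0$ for $u\leq2v$.
The differential equations become
\begin{equation}\label{dphi}
v\frac\partial{\partial v}\Phi^\pm(u,v)=-\Phi^\mp(u-v,v),
\end{equation}
valid for all $u,v>0$ with the upper sign and for $v<u/2$ with the lower
sign.

\section{Reduction of the Problem}

For an integer $k_0$ let
$$\cb(k_0)=\{n\in(\tfrac x4,\tfrac x2]:n\equiv ak\pmod q\text{ for some }
k\in[k_0,k_0+\tfrac z2)\cap\Z\}.$$
Nonzero values of $k_0$ are needed only for the second part of Theorem
\ref{diophantine}.

\begin{lem}\label{double}
The number of members of $\cb(0)$ which are prime or lie in $\e_2$ is at
most $\#(\ca\cap\e_2)$.
\end{lem}
\begin{proof}
We have $\cb(0)\subseteq\ca\cap(\frac x4,\frac x2]$. If $p\in\cb(0)$ then
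$2p\equiv a(2k)\pmod q$ with $0\leq2k<z$, so $2p$ lies in
$\ca\cap\e_2\cap(\frac x2,x]$. Doubling the primes and fixing the members
of $\e_2$ is therefore an injection into $\ca\cap\e_2$.
\end{proof}

\section{Type I Sums}

In this section $\tau<\tau_0$, $\cb=\cb(k_0)$, and
$$D=x^{1/1.9802}=x^{1-\tau_0},\qquad X=\frac{xz}{8q}\asymp z^2.$$
Thus $x^{1/2}\leq D\ll z^2x^{\tau-\tau_0}$. The lattice point argument
below is that of \cite[Section 4]{irving}. We repeat it because we also
need to control square factors.

\begin{lem}\label{typei}
There is a $\delta=\delta(\tau)>0$ such that, uniformly in $a$ and $k_0$,
$$\sum_{d\leq D}\left|\#\cb_d-\frac Xd\right|\ll Xx^{-\delta}
\qquad\text{and}\qquad
\sum_{p\geq x^{1/500}}\#\cb_{p^2}\ll Xx^{-\delta}.$$
\end{lem}
\begin{proof}
We may assume that $0\leq a<q$ and, as $q$ is large, that $z<q$. The map
$(j,k)\mapsto jq+ka$ identifies $\cb$ with the integer points of a
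parallelogram of area $X$ and perimeter $O(z)$. Since $(a,q)=1$, the
condition $d\mid jq+ka$ defines a lattice of determinant $d$. Let $R_1(d)$
be the length of its shortest nonzero vector. The usual count of lattice
points in a convex region gives, for every $d$,
\begin{equation}\label{lattice}
\#\cb_d=\frac Xd+O\left(\frac z{R_1(d)}+1\right).
\end{equation}
For $d\leq D$, Minkowski's theorem gives $R_1(d)\ll D^{1/2}=o(q)$. A
nonzero vector $(j,k)$ of this length has $0<|jq+ka|\ll x$, because
$jq+ka=0$ forces $q\mid k$. By the divisor bound it belongs to
$O(x^\epsilon)$ of the lattices. Hence
$$\sum_{d\leq D}\frac1{R_1(d)}\ll x^\epsilon
\sum_{0<j^2+k^2\ll D}(j^2+k^2)^{-1/2}\ll x^\epsilon D^{1/2}.$$
The first sum in the lemma is therefore $O(x^\epsilon zD^{1/2}+D)$. In the
second only $p\leq x^{1/2}\leq D$ can occur. Using (\ref{lattice}) and
$R_1(p^2)\geq R_1(p)$, we bound it by
$O(Xx^{-1/500}+x^\epsilon zD^{1/2}+D)$. Both bounds suffice.
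\end{proof}

\section{The Weighted Sieve}

We now prove Theorem \ref{sieve}. Throughout this section $\cb$ satisfies
its hypotheses, and $t_p=\log p/\log D$. We write $S(\cc,v)$ for the
number of members of $\cc$ with no prime factor below $D^v$.

\begin{defn}
Let $\eta=0.0044$ and $A_0=1-\frac{15}4\eta$. For real $t$ put
$$W(t)=\max(t-\eta,0),\qquad
V(t)=\max\left(t-\tfrac{11}4\eta,\,W(\tfrac7{16}t)\right).$$
For $u,t>0$ put
$$C(u)=u\min\left(\tfrac7{16}+\tfrac u8,\tfrac12\right),\qquad
B(u)=2W(C(u)),\qquad v(u,t)=\min(t,\tfrac7{16}u).$$
\end{defn}

The function $C$ is increasing and $\frac7{16}u\leq C(u)\leq\frac12u$. It
is the point at which we shall truncate $W$ when the remaining level is
$D^u$.

\begin{defn}
Let $Q(\cc;A,v)$ be the count of the members $n$ of $\cc$ with the
following weights. If $n$ has no prime factor below $D^v$, its weight is
$A$. If exactly one prime $p<D^v$ divides $n$, its weight is $W(t_p)$.
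Otherwise its weight is $0$.
\end{defn}

All these weights are nonnegative when $A\geq0$. The sum which we shall
bound from below is
$$\Sigma=A_0S(\cb,\eta)-\sum_{\eta\leq t_p<1-2\eta}
Q\bigl(\cb_p;V(1-t_p),v(1-t_p,t_p)\bigr).$$

\begin{lem}\label{detect}
At least $\Sigma$ members of $\cb$ have at most two distinct prime factors
and no prime factor below $D^\eta$.
\end{lem}
\begin{proof}
Each $n$ contributes at most $1$ to $\Sigma$, and at most $0$ if it has a
prime factor below $D^\eta$. Suppose that it has no such factor but has at
least three distinct prime factors. Call the smallest three $p_1<p_2<p_3$
and put $t_i=t_{p_i}$. Since
$$t_1+t_2+t_3\leq1.9802=2-\tfrac92\eta,$$
we have $t_1<t_2<1-2\eta$. The term $p=p_1$ counts $n$ with weight
$V(1-t_1)\geq A_0-W(t_1)$. If $t_1<v(1-t_2,t_2)$ then the term $p=p_2$
counts it with weight $W(t_1)$, so the total contribution of $n$ is at
most $0$.

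Otherwise $t_1\geq\frac7{16}(1-t_2)>\frac7{16}(1-t_3)$, and the terms
$p=p_2,p_3$ count $n$ with weights $V(1-t_2)$ and $V(1-t_3)$. (If $p_3$ is
outside the range of summation then $V(1-t_3)=0$.) The contribution of $n$
is now at most
$$A_0-\sum_{i=1}^3\left(1-t_i-\tfrac{11}4\eta\right)
=t_1+t_2+t_3-2+\tfrac92\eta\leq0.$$
\end{proof}

\subsection{Two Recursions}

For upper bounds we use Greaves's weighted form of Buchstab's identity.

\begin{lem}\label{upper}
For all $A$ and all $v>0$,
$$Q(\cc;A,v)=A\,S(\cc,\min(\eta,v))
-\sum_{\eta\leq t_p<v}Q(\cc_p;A-W(t_p),t_p).$$
\end{lem}
\begin{proof}
A number with a prime factor below $D^{\min(\eta,v)}$ has weight $0$ in
every term, as $W$ vanishes on $[0,\eta]$. For any other $n$, let
$p_1<\dots<p_k$ be the primes below $D^v$ which divide it. Its weight on
the right is $A$ if $k=0$. The term $p=p_1$ reduces this to $W(t_{p_1})$,
the term $p=p_2$ reduces it to $0$, and later terms do not count $n$.
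\end{proof}

For lower bounds we use a truncated version. Its advantage is that the
sifting limits on the right may be lowered at will.

\begin{lem}\label{lower}
Let $u>0$ and $t\geq\eta$, and write $C=C(u)$, $B=B(u)$ and
$W^*(y)=W(\min(y,C))$. For any $A$ and any numbers $0<v_p\leq t_p$,
$$Q(\cc;A,t)\geq(A-B)S(\cc,t)+B\,S(\cc,\eta)
-\sum_{\eta\leq t_p<t}Q(\cc_p;B-W^*(t_p),v_p).$$
\end{lem}
\begin{proof}
Since $Q(\cc;A,t)=(A-B)S(\cc,t)+Q(\cc;B,t)$, we may take $A=B$. We have
$0\leq W^*\leq B/2$, so all the weights in the subtracted sum are
nonnegative. This disposes of numbers with a prime factor below $D^\eta$.
For any other $n$, let $p_1<\dots<p_k$ be the primes below $D^t$ which
divide it. Its weight on the right is $B$ if $k=0$, and
$W^*(t_{p_1})\leq W(t_{p_1})$ if $k=1$. If $k\geq2$, the term $p=p_2$
subtracts either $W(t_{p_1})$ or $B-W^*(t_{p_2})$. Each of these is at
least $W^*(t_{p_1})$, so the weight is at most $0$.
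\end{proof}

The next lemma will ensure that $A\geq B$ whenever we apply Lemma
\ref{lower}.

\begin{lem}\label{positive}
\begin{enumerate}
\item If $\eta\leq t'\leq\frac7{16}u$ then $V(u)-W(t')\geq B(u-t')$.
\item If $t\geq\eta$ and $\eta\leq t'\leq\frac7{16}(u-t)$ then
$$B(u)-W(\min(t,C(u)))-W(t')\geq B(u-t-t').$$
\end{enumerate}
\end{lem}
\begin{proof}
If $B(u-t')=0$, the first claim follows from $V(u)\geq W(\frac7{16}u)$. If
not, then $B(u-t')\leq u-t'-2\eta$, whence
$W(t')+B(u-t')\leq u-3\eta\leq V(u)$.

In the second claim we have $\eta\leq t'\leq C(u)$. As $B$ is
nondecreasing we may replace $t$ by $\min(t,C(u))$, and so assume that
$\eta\leq t\leq C(u)$. Then $w=u-t-t'$ satisfies $w\geq\frac9{32}u$. If
$B(w)=0$ the claim holds because $W(t)$ and $W(t')$ are at most $B(u)/2$.
Suppose then that $B(w)>0$. Put $h(u)=u\max(1-2u,0)$, so that
$2C(u)=u-h(u)/8$. Every value of $W$ involved lies on its linear part, and
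the claim becomes
$$h(u)-h(w)\leq16\eta=0.0704.$$
This is clear if the left side is not positive. Otherwise $u<\frac12$, and
since $u-w\leq\frac{23}{41}(u+w)$ we get
$$h(u)-h(w)=(u-w)(1-2(u+w))\leq\frac{23}{41}\cdot\frac18<0.0702.$$
\end{proof}

\subsection{Applying the Linear Sieve}

From now on an integral with lower limit $\eta$ is taken to be $0$ if its
upper limit is less than $\eta$. We define functions $J^\pm$ which imitate
the two recursions. For $u>0$ and $t\geq\eta$ let
$$J^+(u,t;A)=A\,\Phi^+\bigl(u,\min(\eta,\tfrac7{16}u)\bigr)
-\int_\eta^{v(u,t)}J^-(u-y,y;A-W(y))\frac{dy}y.$$
For $\eta\leq t\leq\frac79u$, with $B$ and $W^*$ as in Lemma \ref{lower},
let
\begin{eqnarray*}
J^-(u,t;A)&=&(A-B)\Phi^-(u,t)+B\,\Phi^-(u,\eta)\\
&&{}-\int_\eta^tJ^+(u-y,y;B-W^*(y))\frac{dy}y.
\end{eqnarray*}
Each step lowers $u$ by at least $\eta$, so the recursion terminates.

\begin{lem}\label{mainterm}
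As $D\to\infty$ we have $\Sigma\geq2e^\gamma X\Pi(D)(J+o(1))$, where
$$J=A_0\Phi^-(1,\eta)-\int_\eta^{1-2\eta}J^+(1-t,t;V(1-t))\frac{dt}t.$$
\end{lem}
\begin{proof}
For $d=p_1\cdots p_j$ with $p_1>\dots>p_j$, write $t=t_{p_j}$ and
$D/d=D^u$. We expand $\Sigma$ by using the two recursions alternately.
When $j$ is odd we meet a term $-Q(\cb_d;A,v(u,t))$ with $A\geq0$, and we
apply Lemma \ref{upper} to it. When $j$ is even we meet a term
$Q(\cb_d;A,t)$ with $\eta\leq t\leq\frac79u$, and we apply Lemma
\ref{lower} with $v_p=v(u-t_p,t_p)$. In the latter case $A\geq B(u)$, by
the first part of Lemma \ref{positive} if $j=2$ and by the second part if
$j\geq4$.

After at most $1/\eta$ steps we have bounded $\Sigma$ from below by a sum
of terms
$$\mu(d)A'S(\cb_d,\zeta),\qquad0\leq A'\leq1,$$
with at most two terms for each $d$. In every term $u\geq\frac27\eta$ and
$\frac18\eta\leq\zeta\leq u$, and $d$ has no prime factor below $D^\zeta$.
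Apply Lemma \ref{linear} with $Y=\rho(d)X/d$, $y=D^u$ and $w=D^\zeta$,
using the upper bound for odd $j$ and the lower bound for even $j$. By
(\ref{mertens}) the main term of this bound is
$$2e^\gamma X\Pi(D)\frac{\rho(d)}d\bigl(\Phi^\pm(u,\zeta)+o(1)\bigr).$$
A squarefree number up to $D$ has $O(1)$ divisors $d$ composed of primes
$p\geq D^\eta$. Hence, by (\ref{level}), the remainders contribute
$O(X(\log D)^{-2})=o(X\Pi(D))$ in all.

Finally, for each $j$ the point $(t_{p_1},\dots,t_{p_j})$ ranges over a
fixed polytope in $[\eta,1]^j$, on which $A'\Phi^\pm(u,\zeta)$ is bounded
and continuous. By (\ref{density}) we may replace each sum over $p$,
weighted by $\rho(p)/p$, by an integral against $dt/t$, with an error
$o(1)$. The resulting integrals are those which define $J$.
\end{proof}

\subsection{Transforming the Main Term}

We compare $J^\pm$ with the functions
\begin{eqnarray*}
I^+(u,t;A)&=&A\,\Phi^+(u,t)+\int_0^tW(r)\Phi^-(u-r,t)\frac{dr}r,\\
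I^-(u,t;A)&=&A\,\Phi^-(u,t)
+\int_0^{\min(t,u-t)}W(r)\Phi^+(u-r,t)\frac{dr}r,
\end{eqnarray*}
the second being defined for $t\leq u$. These are suggested by the values
of $Q$ on Selberg's extremal sequences for the linear sieve. If
$t\leq\eta$ then $I^\pm(u,t;A)=A\Phi^\pm(u,t)$. If $t\geq u/2$ then
\begin{equation}\label{large}
I^+(u,t;A)=\frac Au,\qquad I^-(u,t;A)=\int_0^{u-t}\frac{W(r)}{r(u-r)}\,dr.
\end{equation}
If $t<u/2$, differentiation using (\ref{dphi}) gives
\begin{equation}\label{dI}
t\frac\partial{\partial t}I^\pm(u,t;A)=-I^\mp(u-t,t;A-W(t)).
\end{equation}
For the upper sign one should note that the derivative of $\Phi^-(u-r,t)$
vanishes when $r>u-2t$. This accounts for the upper limit of integration
in $I^-$.

\begin{defn}
For $0<t\leq u$, and with $C=C(u)$, let
$$\ell(u,t)=\begin{cases}
0&t\leq C,\\[1ex]
\displaystyle\int_C^{\min(t,u-t)}\frac{W(r)-W(C)}{r(u-r)}\,dr
&C<t\leq\frac79u,\\[3ex]
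\displaystyle\int_0^{u-t}\frac{W(r)}{r(u-r)}\,dr&\frac79u<t\leq u.
\end{cases}$$
The middle integral is oriented, so that it is nonnegative even when
$u-t<C$.
\end{defn}

Put $J^-(u,t;A)=0$ for $\frac79u<t\leq u$, and let $R^+=J^+-I^+$ and
$R^-=I^--J^-$.

\begin{lem}\label{defect}
For $t\geq\eta$ the functions $R^\pm$ are independent of $A$, and
\begin{eqnarray*}
R^+(u,t)&=&\int_\eta^{\min(t,u/2)}R^-(u-y,y)\frac{dy}y,\\
R^-(u,t)&=&\ell(u,t)+\mathbf 1_{t\leq7u/9}\int_\eta^tR^+(u-y,y)\frac{dy}y.
\end{eqnarray*}
\end{lem}
\begin{proof}
We prove the two formulae with the appropriate third arguments understood.
Independence of $A$ then follows by induction.

Let $t_0=\min(\eta,\frac7{16}u)$. By (\ref{large}) and (\ref{dI}),
$$I^+(u,t;A)=A\,\Phi^+(u,t_0)
-\int_{t_0}^{\min(t,u/2)}I^-(u-y,y;A-W(y))\frac{dy}y.$$
If $t_0<y\leq\eta$ then $y>\frac7{16}u$, so
$I^-(u-y,y;A)=A\Phi^-(u-y,y)=0$. The lower limit may thus be replaced by
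$\eta$. Subtracting from $J^+$ gives the first formula.

The second formula follows from (\ref{large}) if $t>\frac79u$. For
$t\leq\frac79u$ it is equivalent to the assertion that
$$\Delta(t)=I^-(u,t;B)-B\,\Phi^-(u,\eta)
+\int_\eta^tI^+(u-y,y;B-W^*(y))\frac{dy}y$$
equals $\ell(u,t)$. Note that $I^+(u-y,y;A)=A/(u-y)$ for $y\geq C$, since
$C>u/3$. Suppose first that $C\geq\eta$. Then $\Delta(t)=0$ for
$\eta\leq t\leq C$, by (\ref{dI}). For $t>C$ we use (\ref{dI}) when
$t<u/2$ and (\ref{large}) when $t>u/2$. As $B=2W(C)$, we find that
$$t(u-t)\Delta'(t)=\begin{cases}
W(t)-W(C)&C<t<u/2,\\
W(C)-W(u-t)&t>u/2.
\end{cases}$$
Integration gives $\Delta(t)=\ell(u,t)$. If instead $C<\eta$, then $B=0$
and $W^*=0$, so
$$\Delta(t)=I^-(u,t;0)=\int_0^{\min(t,u-t)}\frac{W(r)}{r(u-r)}\,dr.$$
This again equals $\ell(u,t)$, because $W$ vanishes on $[0,C]$.
\end{proof}

\begin{lem}\label{gain}
We have $J>0.0369-L$, where
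$$L=\int_\eta^{1-2\eta}R^+(1-t,t)\frac{dt}t.$$
\end{lem}
\begin{proof}
The quantity $J+L$ is obtained from $J$ by writing $I^+$ for $J^+$. For
$\eta\leq t\leq\frac12$ we have $V(1-t)=A_0-W(t)$. Hence (\ref{dI}) and
(\ref{large}) give
$$J+L=I^-(1,\tfrac12;A_0)-\int_{1/2}^{1-2\eta}\frac{V(1-t)}{t(1-t)}\,dt
=\int_\eta^{1/2}\frac{W(t)-V(t)}{t(1-t)}\,dt.$$
The numerator is $t-\eta$ on $[\eta,\frac{16}7\eta]$, it is $\frac9{16}t$
on $[\frac{16}7\eta,\frac{28}9\eta]$, and it is $\frac74\eta$ on
$[\frac{28}9\eta,\frac12]$. We omit the factor $1/(1-t)$ in the first two
ranges and note that $\frac{28}9\eta<\frac1{73}$. This yields
$$J+L\geq\eta\left(\frac74-\log\frac{16}7+\frac74\log72\right)
=0.03699\ldots.$$
\end{proof}

\subsection{Bounding the Sum $L$}

By Lemma \ref{defect}, $L$ is a sum of many multiple integrals. The
following lemma bounds all of them together by a single integral.

\begin{lem}\label{moments}
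Suppose that $P_0,P_1$ are nonnegative measurable functions with
$$\ell(u,u/s)\leq P_0(s)+uP_1(s)\qquad(0<u\leq1,\ s\geq1).$$
Then
$$L\leq\int_1^\infty\left(\frac45P_0(s)+m(s)P_1(s)\right)ds,
\qquad\text{where}\quad m(s)=\frac{s(3s+2)}{10(s+1)^2}.$$
\end{lem}
\begin{proof}
Write $u_0=1$, $u_j=1-t_1-\dots-t_j$ and $s_j=u_j/t_j$. Iterating Lemma
\ref{defect}, and enlarging the ranges of integration, we get
$$L\leq\sum_{k\geq1}\int\ell(u_{2k},t_{2k})
\frac{dt_1\cdots dt_{2k}}{t_1\cdots t_{2k}},$$
the integral being over
$$1>t_1>\dots>t_{2k}>0,\qquad s_{2j}\geq\tfrac97\ \ (j<k),\qquad
s_{2k}\geq1.$$
We take the $s_j$ as new variables. Since $t_j=u_{j-1}/(s_j+1)$, the
measure becomes $\prod ds_j/(s_j+1)$, the condition $t_j<t_{j-1}$ becomes
$s_{j-1}<s_j+1$, and $u_{2k}=\prod s_j/(s_j+1)$. For $\nu=0,1$ put
$$g_\nu(s)=\frac{s^\nu}{(s+1)^{\nu+1}},\qquad
G_\nu(\sigma)=\int_0^\sigma g_\nu(s)\,ds,$$
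and define a positive operator on functions on $[2,\infty)$ by
$$(T_\nu M)(\sigma)=\int_{2/7}^\sigma g_\nu(r)
\int_{9/7}^{r+1}g_\nu(s)M(s+1)\,ds\,dr.$$
Integrating over $s_1,\dots,s_{2k-1}$ in turn, we obtain
$$L\leq\sum_{\nu=0,1}\int_1^\infty P_\nu(s)g_\nu(s)
\sum_{k\geq1}(T_\nu^{k-1}G_\nu)(s+1)\,ds.$$
Let $M_0(\sigma)=\frac45\sigma$ and $M_1(\sigma)=\frac1{10}(3\sigma-1)$.
We shall show that
\begin{equation}\label{super}
G_\nu(\sigma)+(T_\nu M_\nu)(\sigma)\leq M_\nu(\sigma)\qquad(\sigma\geq2).
\end{equation}
By induction, every partial sum of $\sum_kT_\nu^{k-1}G_\nu$ is then at
most $M_\nu$. The lemma follows, since $g_0(s)M_0(s+1)=\frac45$ and
$g_1(s)M_1(s+1)=m(s)$.

For $\nu=0$, the inequality (\ref{super}) reads
$$\log(\sigma+1)\leq\frac8{35}+\frac{36}{35}\log\frac{7(\sigma+1)}9.$$
At $\sigma=2$ the two sides are $1.0986\ldots$ and $1.1000\ldots$, and the
right side has the larger derivative.

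For $\nu=1$ let
$$\psi(r)=\int_{9/7}^{r+1}\frac s{s+1}\,ds
=r-\frac27-\log\frac{7(r+2)}{16}.$$
We have $g_1\leq\frac14$, and $m(s)\leq\frac{11}{40}\frac s{s+1}$ for
$s\leq3$. So the left side of (\ref{super}) at $\sigma=2$ is at most
\begin{eqnarray*}
\log3-\frac23+\frac{11}{160}\int_{2/7}^2\psi(r)\,dr
&=&\log3-\frac23+\frac{11}{160}\left(\frac{156}{49}-4\log\frac74\right)\\
&=&0.4969\ldots,
\end{eqnarray*}
whereas $M_1(2)=\frac12$. Also $m(s)\leq\frac3{10}\frac s{s+1}$ for all
$s$, so the derivative of the left side is at most
$g_1(\sigma)(1+\frac3{10}\psi(\sigma))$. This is at most $\frac3{10}$
provided that
$$\frac{10}3\leq\frac{16}7+\frac1\sigma+\log\frac{7(\sigma+2)}{16}.$$
The right side equals $3.345\ldots$ at $\sigma=2$ and increases for
$\sigma\geq2$. This proves (\ref{super}).
\end{proof}

\begin{lem}\label{loss}
We have $L<0.0363$.
\end{lem}
\begin{proof}
We choose $P_0$ and $P_1$ in Lemma \ref{moments}. For $s\geq\frac{16}7$ we
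have $\ell(u,u/s)=0$, and we take both to be $0$. The function $m$ is
increasing, with
$$m(\tfrac97)=\tfrac{369}{2560}<\tfrac45\cdot41\eta,\qquad
m(2)=\tfrac8{45}.$$

Suppose first that $1\leq s<\frac97$. Then
$$\ell(u,u/s)=\int_0^{1-1/s}\max\left(1-\frac\eta{ur},0\right)
\frac{dr}{1-r}.$$
For $y>0$ and $y_0\geq2$ we have
$\max(1-1/y,0)\leq(1-2/y_0)+y/y_0^2$, and both terms on the right are
nonnegative. We use this with $y=ur/\eta$ and $y_0=\max(2,41r)$, and let
the integrals of the two terms be $P_0(s)$ and $uP_1(s)$. It follows that
$$\frac45P_0(s)+m(s)P_1(s)\leq\frac45\int_0^{1-1/s}\frac{\phi(r)}{1-r}\,dr,$$
where $\phi(r)=41r/4$ for $r\leq\frac2{41}$ and $\phi(r)=1-1/(41r)$
otherwise. The contribution of this range of $s$ is therefore at most
$$\frac45\int_0^{2/9}\phi(r)
\left(\frac9{7(1-r)}-\frac1{(1-r)^2}\right)dr.$$
We bound the bracket by $\frac27$ for $r\leq\frac2{41}$ and integrate
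exactly elsewhere. The result is
\begin{equation}\label{L1}
\frac45\left(\frac1{287}+\frac97\log\frac{351}{287}
-\frac2{287}\log\frac{39}7-\frac{40}{41}\cdot\frac{64}{273}\right)
=0.01729\ldots.
\end{equation}

Now suppose that $\frac97\leq s<\frac{16}7$. Put $c=C(u)/u$ and
$\xi=\min(1/s,1-1/s)$, and let
$$K(c,\xi)=\int_c^\xi\frac{r-c}{r(1-r)}\,dr
=c\log\frac c\xi+(1-c)\log\frac{1-c}{1-\xi}\geq0.$$
As $W$ is nondecreasing with slope at most $1$, we have
$\ell(u,u/s)\leq K(c,\xi)$. We take
$$P_0(s)=K(\tfrac7{16},\xi)=\begin{cases}
\log s-\frac7{16}\log(s-1)-H&s\leq2,\\
\log s-\frac9{16}\log(s-1)-H&s\geq2,
\end{cases}$$
where $H=\frac7{16}\log\frac{16}7+\frac9{16}\log\frac{16}9=0.685314\ldots$.

If $s\geq2$ then $\ell(u,u/s)$ vanishes unless $\frac7{16}\leq c<\xi$, in
which case $K(c,\xi)\leq P_0(s)$. So here we may take $P_1(s)=0$. If $s<2$
we use the convexity of $K$ in $c$. We have
$c=(1-\theta)\frac7{16}+\theta\cdot\frac12$ with $\theta=\min(2u,1)$, and
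$$K(\tfrac12,\xi)-K(\tfrac7{16},\xi)
=\frac1{16}\log\frac1{s-1}-(\log2-H)\leq\frac1{16}\log\frac8{9(s-1)}.$$
We may therefore take
$$P_1(s)=\frac18\max\left(\log\frac8{9(s-1)},0\right)
\qquad(\tfrac97\leq s<2).$$

The contribution of $P_0$ from $\frac97\leq s<\frac{16}7$ is
$$\frac45\left(\int_{9/7}^{16/7}\log s\,ds
-\frac7{16}\int_{2/7}^1\log r\,dr
-\frac9{16}\int_1^{9/7}\log r\,dr-H\right).$$
The three integrals are $0.566432\ldots$, $-0.356353\ldots$ and
$0.037404\ldots$, so this equals
\begin{equation}\label{L2}
0.01278\ldots.
\end{equation}
The contribution of $P_1$ is at most
\begin{equation}\label{L3}
\frac1{45}\int_{2/7}^{8/9}\log\frac8{9r}\,dr
=\frac1{45}\left(\frac{38}{63}-\frac27\log\frac{28}9\right)
=0.00619\ldots.
\end{equation}
Adding (\ref{L1}), (\ref{L2}) and (\ref{L3}) gives
$L<0.0173+0.0128+0.0062=0.0363$.
\end{proof}

\subsection{Completing the Proof of Theorem \ref{sieve}}

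Lemmas \ref{gain} and \ref{loss} show that $J>0.0006$. Since
$2e^\gamma>3.5$, Lemma \ref{mainterm} gives $\Sigma\geq0.002X\Pi(D)$ for
large $D$. The theorem now follows from Lemma \ref{detect}.

\section{Proof of the Theorems}

\subsection{Proof of Theorem \ref{mainthm}}

Let $\tau<\tau_0$ and $D=x^{1/1.9802}$. By the first estimate in Lemma
\ref{typei} we may apply Theorem \ref{sieve} to $\cb(k_0)$, with $\rho=1$
and $X\asymp z^2$. We have $D^{0.0044}>x^{1/500}$. Hence, by the second
estimate, only $O(z^2x^{-\delta})$ of the numbers produced fail to be
squarefree. We conclude the following.

\begin{lem}\label{almost}
If $\tau<\tau_0$ and $q$ is large then, uniformly in $a$ and $k_0$, the
set $\cb(k_0)$ has $\gg z^2/\log z$ members which are either primes or
products of two distinct primes exceeding $x^{1/500}$.
\end{lem}

Taking $k_0=0$ and applying Lemma \ref{double}, we obtain Theorem
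\ref{mainthm}.

\subsection{Proof of Theorem \ref{diophantine}}

Fix $\tau'\in(\tau,\tau_0)$, and let $b/q$ run through the convergents to
$\alpha$, so that $|\alpha-b/q|\leq q^{-2}$. Put $x=q^{2/(1+\tau')}$ and
$z=x/q$. Choose $a$ with $ab\equiv1\pmod q$, and let $k_0$ be an integer
nearest to $-q\beta$. If $n\in\cb(k_0)$ then $bn\equiv k\pmod q$ for some
$k$ with $|k+q\beta|\leq z$, and so
$$\|n\alpha+\beta\|\leq\frac zq+\frac x{q^2}=2x^{-\tau'}.$$
For large $q$ this is less than $n^{-\tau}$. Since $n>x/4\to\infty$, the
second part of the theorem follows from Lemma \ref{almost}, applied with
$\tau'$ in place of $\tau$.

For the first part we take $\beta=0$ and
$$\lambda=\min\left(\frac1{500},\frac{\tau'-\tau}2\right),\qquad
\kappa=\frac\lambda2.$$
If Lemma \ref{almost} supplies a product of two primes, this is a solution
of the required kind. Otherwise it supplies a prime
$p_1\in(\frac x4,\frac x2]$. Choose any prime
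$p_2\in(x^\lambda,2x^\lambda]$ and let $n=p_1p_2\leq x^{1+\lambda}$. As
$\lambda(1+\tau)<\tau'-\tau$, for large $q$ we have
$$\|n\alpha\|\leq p_2\|p_1\alpha\|\leq4x^{\lambda-\tau'}
\leq x^{-\tau(1+\lambda)}\leq n^{-\tau},$$
and $p_1>p_2>n^\kappa$. In either case the solution exceeds $x/4$, so
there are infinitely many.

\end{document}
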